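# First-order phase separation of weakly interacting Bose-Fermi mixtures at zero and finite temperatures: A variational study

Claude

*Autonomous unpublished manuscript*

**Abstract.** Repulsive Bose-Fermi mixtures are expected to separate into a boson-rich and a fermion-rich phase. So far the transition has been inferred from approximate free energies, such as the large-N effective potential. We prove that it occurs in the many-body Hamiltonian itself. The gas is three-dimensional, the repulsive pair potentials have short range and lie in the Born regime, and the mass ratio is arbitrary. At every sufficiently small but fixed coupling, the exact pressure in the thermodynamic limit has a kink at which both densities jump, provided $\lambda_{BF}^2\,\partial\rho_0/\partial\mu_F>\lambda_{BB}$, where $\rho_0$ is the ideal Fermi gas density. The result holds at zero and finite temperatures, and the criterion is sharp at leading order. We determine the transition point and the coexisting densities to leading order. The lever rule is then exact in a box potential. In harmonic traps, the local density approximation with the limiting equation of state allows only one boson-rich region.

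## I. INTRODUCTION

Phase separation between bosons and fermions is familiar from liquid $^3$He-$^4$He mixtures [1]. Quantum degenerate mixtures of $^6$Li and $^7$Li [2] brought the problem to dilute gases with tunable interactions, and the interface between the separated phases has been probed in $^6$Li-$^{41}$K mixtures [3]. We consider one bosonic and one fermionic component with repulsive interactions.

Mean-field theory predicts separation at zero temperature in trapped [4] and uniform [5] mixtures. It has also been used to study tricritical points and interface tensions [6,7]. Kim and Chien [8] derived a finite-temperature effective potential at leading order in a large-N expansion. They located the transition numerically from a loop of that potential and constructed phase diagrams for box and harmonic confinement. Later work has included correlations through quantum Monte Carlo and variational calculations [9]. On the rigorous side, Cárdenas *et al.* [10] derived the fermion-mediated interaction and an associated instability, in a fixed volume and in the limit of infinite Fermi momentum.

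These results do not show that the exact free energy is singular. Even an exact limiting formula, such as those known for infinitely long-ranged forces [11], would not show it, because smooth functions can converge to a function with a kink. Transitions at fixed interactions have been proved for several classical continuum models [12-15] and for quantum particles with Boltzmann statistics [16]. We know of no such proof for a continuum Bose-Fermi mixture.

Here we give one at weak coupling. No symmetry relates the two phases, and their excitations, phonons and particle-hole pairs, are gapless. We therefore avoid expansions around either phase. We select a smallest domain whose free energy is lower than a prescribed bulk value, show that it contains essentially one phase, and fill space with copies of it.

Several ingredients are borrowed. The contours and the induction on volume follow the spirit of Pirogov-Sinai theory [17]. The local energy bounds use the cell method of Lieb and Yngvason [18]. We also use localization in Fock space [19], Matheron's "dead leaves" covering, Shearer's entropy argument, and De Giorgi's device of averaging over boundary layers.

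Section II sets up the Hamiltonian and a local grand potential. Section III states the theorem and proves it from two lemmas. Sections IV and V give the consequences for box and harmonic potentials, and Sec. VI concludes. The lemmas are proved in the Appendices.

## II. VARIATIONAL FORMALISM OF BOSON-FERMION MIXTURES

We set $\hbar=k_B=2m_B=1$ and use a fixed length unit of the order of the Fermi wavelength. For spinless bosons at $x_i$ and spinless fermions at $y_j$, the Hamiltonian is $H=H_B+H_F+U$, where

$$
H_B=-\sum_i\nabla_{x_i}^2,\qquad H_F=-\sum_j\frac{\nabla_{y_j}^2}{2m_F},\qquad
U=\sum_{i<i'}U_{BB}(x_i-x_{i'})+\sum_{i,j}U_{BF}(x_i-y_j). \tag{1}
$$

The potentials are even and nonnegative, and they vanish beyond a fixed distance $R_0$. They depend on a small parameter $\epsilon$, with

$$
\lambda_{BF}\equiv\int U_{BF}=\epsilon,\qquad \lambda_{BB}\equiv\int U_{BB}=g\epsilon^2,\qquad
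\|U_{BF}\|_{3/2}+\epsilon^{-1}\|U_{BB}\|_{3/2}\to0 \tag{2}
$$

as $\epsilon\to0$. Here $g>0$ is fixed. The chemical potentials are $\mu_B=\epsilon\nu$ and $\mu_F=\mu$.

In this scaling the fermion-mediated attraction competes with the boson repulsion. The boson-rich phase has a density of order $1/\epsilon$ and a healing length of order $\xi\equiv\epsilon^{-1/2}$. For potentials of fixed shape and range $R\le R_0$, the last condition in Eq. (2) says $R\gg\epsilon$. This is the Born condition that the range exceed the scattering length. It allows $R$ to be much smaller than the boson spacing $\epsilon^{1/3}$.

A state $\omega$ in a bounded region is a density matrix on its Fock space that commutes with the fermion number and has finite mean energy and particle numbers. Let $A$ be a union of cubes in the region, and let $|A|$ be its volume **in units of $\xi^3$**. We define

$$
F_\omega(A)=\xi^{-3}\Big[\langle H-\epsilon\nu N_B-\mu N_F\rangle_A-TS(\omega_A)\Big]+\big[p_B+p_F(\mu)\big]|A| . \tag{3}
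$$

Here $\omega_A$ is the restriction to $A$. The expectation contains the kinetic energy in $A$, taken as the Neumann quadratic form, and the interactions between particles that both lie in $A$. The functions $p_B$ and $p_F(\mu)$ are the ideal-gas pressures at temperature $T\ge0$, with the bosons at zero chemical potential. We also use the additive quantity

$$
E_\omega(A)=\xi^{-3}\langle H_B+H_F+\epsilon N_B+N_F\rangle_A .
$$

Positivity of the potentials and strong subadditivity of the entropy [20] give

$$
F_\omega(A\cup A')+F_\omega(A\cap A')\ge F_\omega(A)+F_\omega(A'). \tag{4}
$$

In particular, $F_\omega$ is superadditive on disjoint sets. If a random union $A$ of cubes of $D$ contains each cube with the same probability $P$, then

$$
\mathbb E\,F_\omega(A)\le P\,F_\omega(D). \tag{5}
$$

To see this, build $A$ and $D$ by adding cubes in the same order. By Eq. (4), the increment of $F_\omega$ due to a cube of $A$ is at most its increment in $D$. Averaging gives Eq. (5).

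By the Gibbs variational principle, the exact pressure $p$ is determined by

$$
f\equiv p_B+p_F(\mu)-p=\lim_{\Lambda\to\mathbb R^3}\frac{\inf_\omega F_\omega(\Lambda)}{|\Lambda|}. \tag{6}
$$

The limit over cubes exists by superadditivity, and $p$ is convex in $(\nu,\mu)$.

We will compare $f$ with the effective potential

$$
W_\nu(n)=\frac g2n^2-\nu n+p_F(\mu)-p_F(\mu-n),\qquad n=\lambda_{BF}\rho_B\ge0. \tag{7}
$$

Up to the constant $p_B+p_F(\mu)$, this is the condensed branch of the large-N potential of Ref. [8]. Writing $\rho_0=\partial p_F/\partial\mu$, we have $W_\nu(n)=n[w(n,\mu)-\nu]$ with

$$
w(n,\mu)=\frac g2n+\int_0^1\rho_0(\mu-sn)\,ds,\qquad \nu_*(\mu)\equiv\min_{n\ge0}w(n,\mu). \tag{8}
$$

At $T=0$, $\rho_0\propto\max(\mu,0)^{3/2}$. At $T>0$, $\rho_0$ is the convolution of this function with a positive kernel. Thus $\rho_0$ is convex and $w$ is jointly convex.

If $\rho_0'(\mu)>g$, then $w$ is strictly convex in $n$, has negative slope at $n=0$, and grows at infinity. It has a unique minimizer $n_*>0$. Consequently $W_{\nu_*}\ge0$, with zeros only at $n_-\equiv0$ and $n_+\equiv n_*$.

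## III. PHASE SEPARATION AND THE FIRST-ORDER TRANSITION

The equilibrium densities $(\rho_B,\rho_F)$ are the subgradients of $p$ with respect to $(\mu_B,\mu_F)$. A first-order transition occurs where they are not unique.

**Theorem.** *Fix $m_F$, $g$, and a family of potentials satisfying Eq. (2).*

*(i) As $\epsilon\to0$, $p\to p_B+p_F(\mu)-\min_nW_\nu(n)$, locally uniformly in $T\ge0$, $\mu$, and $\nu$.*

*(ii) Let $(T,\mu)$ range over a compact set on which $\rho_0'(\mu)>g$. There is $\epsilon_0>0$ such that for every $0<\epsilon<\epsilon_0$ the exact pressure is not differentiable at some $\nu=\nu_c(\epsilon,T,\mu)$. At this point there are two equilibrium pairs $(\rho_B^\pm,\rho_F^\pm)$. Uniformly as $\epsilon\to0$,*

$$
\nu_c\to\nu_*,\qquad \lambda_{BF}\rho_B^\pm\to n_\pm,\qquad \rho_F^\pm\to\rho_0(\mu-n_\pm). \tag{9}
$$

*(iii) If $\rho_0'(\mu)\le g$, any jump of $\lambda_{BF}\rho_B$ or $\rho_F$ at bounded $\nu$ tends to zero with $\epsilon$.*

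Part (ii) is the main result. Part (i) is proved in Appendix A. Part (iii) follows from it: in that case $W_\nu$ is strictly convex, so the limiting pressure is differentiable, and the subgradients of $p$ converge to its gradient.

To prove (ii), it suffices to consider arbitrary sequences with $\epsilon\to0$, convergent $(T,\mu)$, and $\nu\to\nu_*$. The values $n_*$ and $\nu_*$ refer to the limit. The symbol $o(1)$ denotes an error that vanishes at fixed auxiliary parameters, uniformly in the state and in the shape of the domain. Constants $C$ do not depend on the auxiliary parameters. Sides of cubes are given in units of $\xi$, and all inequalities are meant for sufficiently small $\epsilon$.

### Local stability

For a bounded function $\zeta$ with unit integral, let $n[\zeta]=\epsilon\xi^{-3}\sum_i\zeta(x_i/\xi)$. For a box $Q$, let $n_Q=n[1_Q/|Q|]$, and let $N_{\rm ex}$ count the bosons in $Q$ outside its constant mode. Cubes of the unit lattice are called *cells*.

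**Lemma 1.** *Let $Q$ be a cube of fixed side, or two cells sharing a face.*

*(a) Every state satisfies $F_\omega(Q)\ge-o(1)$ and $E_\omega(Q)\le C[|Q|+F_\omega(Q)]$.*

*(b) If $F_\omega(Q)\to0$ along a sequence of states, then*

$$
\epsilon\xi^{-3}\langle N_{\rm ex}\rangle\to0,\qquad
\Big\langle\min_\pm|n_Q-n_\pm|\Big\rangle\to0,\qquad
\big\langle|n[\zeta]-n_Q|\big\rangle\to0
$$

*for every fixed $\zeta$ supported in $Q$.*

For a cell $c$, let $\hat n_c=n[\zeta_c]$, where $\zeta_c=\prod_{k=1}^3 2\sin^2(\pi x_k)$ on $c$ and zero elsewhere. The *sign* of $c$ is $+$ if $\hat n_c\ge n_*/2$ and $-$ otherwise. Disagreement with a prescribed sign is measured by

$$
d_c^\pm=\min\big\{1,\max\{0,\pm(2-4\hat n_c/n_*)\}\big\}.
$$

Thus $d_c^\sigma=0$ when $c$ has sign $\sigma$.

There is $\tau>0$ such that, whenever $c$ and $c'$ coincide or share a face,

$$
F_\omega(c\cup c')\ge\tau\big(1-2\langle d_c^++d_{c'}^-\rangle\big)-o(1). \tag{10}
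$$

If the expectation is at least $1/2$, this follows from Lemma 1(a). Otherwise $F_\omega(c\cup c')$ is bounded away from zero, since Lemma 1(b) would force the expectation to approach one.

### Gluing and covering

A state in $A$ is *$\sigma$-standard* if, within the interaction range $R_0$ of the surface of $A$, it has no fermions and the bosons are in the coherent state of constant amplitude $\sqrt{n_\sigma/\epsilon}$.

A product of $\sigma$-standard states in disjoint regions is $\sigma$-standard in their union. The amplitudes match, so no kinetic energy is added. Only the coherent layers interact across a common surface, which adds $O(1/\xi)$ to $F$ per cell face.

A *block* is a cube of the lattice with integer spacing $K$. Two blocks are neighbors if they touch, so each has 26 neighbors. For a finite union $D$ of blocks, $\#D$ is their number, and $\partial D$ is the set of its blocks with a neighbor outside $D$. For a union $A$ of cells, put

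$$
m_A^\sigma=\frac1{|A|}\sum_{c\subset A}\min\{1,\langle d_c^\sigma\rangle/\delta\}.
$$

This is a concave function of the state.

**Lemma 2.** *There is a constant $C_0\ge2\tau$ with the following property. For each $\eta\in(0,1)$ one can choose $K$ and $\delta\in(0,1)$ so that, for every $D$, $\omega$, and $\sigma$, there is a $\sigma$-standard state $\omega'$ in $D$ with*

$$
F_{\omega'}(D)\le F_\omega(D)+K^2\sum_{B\in\partial D}\big(\eta+C_0m_B^\sigma\big). \tag{11}
$$

Lemma 2 turns a state in a domain of arbitrary shape into a bound on the exact pressure:

$$
f|D|\le F_\omega(D)+K^2\sum_{B\in\partial D}\big(54\eta+C_0m_B^\sigma+26C_0m_D^\sigma\big). \tag{12}
$$

To derive this, take all block translates of $D$ that meet a large cube $\Lambda$, in uniformly random order. Assign each block of $\Lambda$ to the first translate that covers it. Each translate then has a visible part.

Away from the surface of $\Lambda$, each block of a translate is visible with probability $1/\#D$. Consider two neighboring blocks of one translate. The number $k$ of translates covering the second but not the first is at most $\#\partial D$. The probability that the first is visible and the second is hidden is

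$$
\frac1{\#D}-\frac1{\#D+k}\le\frac{\#\partial D}{(\#D)^2}.
$$

Place an independent copy of $\omega$ in each translate, restrict it to the visible part, and apply Lemma 2. Take the product of the resulting states, replacing $\eta$ by $2\eta$ to pay for their mutual interaction. By Eq. (5) and the probabilities just found, each interior translate contributes on average at most $1/\#D$ times the right side of Eq. (12). The other translates contribute a surface term. Letting $\Lambda$ grow proves Eq. (12).

### A smallest favorable domain

A boundary condition for $D$ assigns a sign $\sigma(B')$ to every block outside $D$, with equal signs on neighboring outside blocks. Choose $f'$ with $f<f'<f+\epsilon$. Part (i) gives $f'=o(1)$. Define

$$
G(D,\sigma,\omega)=F_\omega(D)-f'|D|+K^2\sum_{(B,B')}\big(55\eta+C_0m_B^{\sigma(B')}\big), \tag{13}
$$

where the sum runs over neighboring blocks with $B$ in $D$ and $B'$ outside. The constant $\eta$ is specified below.

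For a sufficiently large cube, $\inf_\omega G<0$. Choose a pair $(D,\sigma)$ with the fewest blocks among those with $G_{\min}\equiv\inf_\omega G<0$. Fix a state $\omega$ with

$$
G(D,\sigma,\omega)<\min\{0,G_{\min}+\epsilon\}. \tag{14}
$$

Every domain with fewer blocks has $G\ge0$ for all states and boundary conditions. We now show that $\omega$ contains essentially one phase.

### Contours

Let $0<a\le1/4$. Given the signs of all cells in $D$, label a block of $D$ by $\pm$ if at least a fraction $1-a$ of its cells have that sign, and by $0$ otherwise. Outside blocks are labeled by the boundary condition.

A block is *correct* if it and all its neighbors have the same nonzero label. A *contour* $\Gamma$ is a connected component of the incorrect blocks. It is finite and meets $D$.

We use a standard fact [21]: if a set of blocks and its complement are both connected, then the blocks of the set that neighbor the complement are connected. Apply this to a component $V_i$ of the complement of $\Gamma$. Its blocks next to $\Gamma$ are correct, so they share one label $\sigma_i$.

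Fix any block $B_0$, inside or outside $D$. A contour *surrounds* $B_0$ if $B_0$ is not in the infinite component of its complement. If no contour surrounds $B_0$, a path from $B_0$ to infinity can be rerouted around each contour through correct blocks. Then $B_0$ has the label $\sigma_\infty$ of the distant blocks.

A *marked contour* $\gamma$ consists of a contour $\Gamma$ surrounding $B_0$ in some sign configuration, together with the signs $s_c$ of the cells of $D$ in $\Gamma$ and in its neighboring blocks. The sum over these cells,

$$
X_\gamma=\sum_c d_c^{s_c},
$$

vanishes when the marking agrees with the actual signs.

We claim that $a$ and $\eta$ can be chosen so that every state $\omega'$ in $D$ satisfies

$$
G(D,\sigma,\omega')\ge c_2\,\#\Gamma-C'\langle X_\gamma\rangle_{\omega'}, \tag{15}
$$

with $c_2>0$ and $C'$ independent of $\epsilon$, $D$, and $\gamma$.

*Cost of cutting.* Split $D$ into $D\cap\Gamma$ and the domains $D_i=D\cap V_i$. Give $D_i$ the boundary sign $\sigma_i$ outside $V_i$, and keep the old signs on $V_i\setminus D$. This is an allowed boundary condition, so $G(D_i)\ge0$ by minimality.

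The cut creates at most $26\,\#\Gamma$ new pairs in Eq. (13). The block $B$ of a new pair has label $\sigma_i$, and hence

$$
m_B^{\sigma_i}\le a+\frac1{\delta K^3}\sum_{c\subset B}\langle d_c^{s_c}\rangle .
$$

Let $\mathcal B_\Gamma$ denote the old boundary terms with $B$ in $\Gamma$. Superadditivity gives

$$
G(D,\sigma,\omega')\ge F_{\omega'}(D\cap\Gamma)+\mathcal B_\Gamma-\big[26K^2(55\eta+C_0a)+o(1)\big]\#\Gamma-C'\langle X_\gamma\rangle . \tag{16}
$$

*Energy of the contour.* A *defect* is a block labeled $0$, or two blocks that share a face and have opposite nonzero labels. Every block of $\Gamma$ has a defect in its $3\times3\times3$ neighborhood, and this defect lies in $\Gamma$. A maximal disjoint family of defects in $\Gamma$ therefore has at least $\#\Gamma/54$ members. There are three types.

1. In a block labeled $0$, each sign occupies more than $aK^3$ cells. In a cubic grid, a set of $v$ vertices comprising at most half the grid has at least ${\rm const}\times v^{2/3}$ edges to its complement [22]. Thus at least ${\rm const}\times a^{2/3}K^2$ cell faces separate opposite signs. At least one sixth of these cell pairs can be chosen disjoint, and Eq. (10) applies to each.

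2. If both blocks of a pair lie in $D$, at least $(1-2a)K^2$ rows of cells through the two blocks contain both signs. This gives as many disjoint pairs for Eq. (10).

3. Suppose one block $B$ lies in $D$ and the other lies outside, with sign $\sigma'$. At least $(1-a)K^3$ cells of $B$ are marked $-\sigma'$. For each of them, Eq. (10) with $c=c'$ gives
$$
F_{\omega'}(c)+C_0\langle d_c^{\sigma'}\rangle\ge\tau-2\tau\langle d_c^{s_c}\rangle-o(1).
$$
The sum of the left sides, divided by $K$, is at most $F_{\omega'}(B)+C_0K^2m_B^{\sigma'}+o(1)$.

Unused cells contribute at least $-o(1)$ each. Adding the disjoint defects yields

$$
F_{\omega'}(D\cap\Gamma)+\mathcal B_\Gamma\ge\big[c_1a^{2/3}K^2-o(1)\big]\#\Gamma-2\tau\langle X_\gamma\rangle, \tag{17}
$$

where $c_1>0$ depends only on $\tau$. We fix $a$, and then $\eta$, so small that $c_1a^{2/3}>26(55\eta+C_0a)$. Lemma 2 then fixes $K$ and $\delta$. None of these choices depends on $D$ or $\epsilon$. Equations (16) and (17) prove Eq. (15).

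### Measuring a contour

A sharp measurement of the signs would cost infinite kinetic energy, and even a smooth measurement of all cells would cost an amount proportional to the volume. We use a measurement whose cost is proportional to the size of the contour it finds.

Add an empty outcome $\gamma=\emptyset$, with $X_\emptyset=0$ and $\#\Gamma=0$. Define the following symmetric functions of the boson positions, with their probabilities and conditional states:

$$
J_\gamma=\frac{e^{-\xi X_\gamma}}{\big(\sum_{\gamma'}e^{-2\xi X_{\gamma'}}\big)^{1/2}},\qquad
P_\gamma=\langle J_\gamma^2\rangle_\omega,\qquad
\omega_\gamma=\frac{J_\gamma\omega J_\gamma}{P_\gamma}. \tag{18}
$$

Let $\bar k=\sum_\gamma P_\gamma\#\Gamma$. The number of marked contours with $k$ blocks is at most $C_K^k$, with $C_K$ depending only on $K$. Any probability distribution on the outcomes therefore has Shannon entropy at most ${\rm const}\times(1+\text{mean of }\#\Gamma)$. We need three estimates.

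First, the localization identity [23] shows that the measurement raises the mean energy by the expectation of

$$
\sum_\gamma|\nabla J_\gamma|^2\le\xi^2\sum_\gamma J_\gamma^2|\nabla X_\gamma|^2 .
$$

The inequality holds because the left side is $\xi^2$ times the variance of $\nabla X_\gamma$ in the distribution $J_\gamma^2$. Now $|\nabla\zeta_c|^2\le C\zeta_c$, and $d_c^\pm$ varies only where $\hat n_c\le n_*$. Hence $|\nabla d_c^\pm|^2\le C\epsilon\xi^{-5}$ in the original length units. Different cells involve different particles, so the energy increase is $o(1)\bar k$.

Second, a measurement of this form satisfies

$$
\sum_\gamma P_\gamma S(\omega_\gamma)\ge S(\omega)+\sum_\gamma P_\gamma\ln P_\gamma .
$$

Because of the factor $\xi^{-3}$ in Eq. (3), the entropy loss costs $o(1)(1+\bar k)$.

Third, the denominator in Eq. (18) is at least one, so $2\xi X_\gamma\le-\ln J_\gamma^2$. The entropy bound, applied at each particle configuration, gives

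$$
\sum_\gamma P_\gamma\langle X_\gamma\rangle_{\omega_\gamma}\le o(1)(1+\bar k).
$$

The boundary term in Eq. (13) does not increase on average, since it is concave and $J_\gamma$ commutes with every $d_c^\pm$. Use Eq. (15) and $G_{\min}<0$ for nonempty outcomes, and $G\ge G_{\min}$ for the empty one. Together with Eq. (14), this gives

$$
c_2\bar k-o(1)(1+\bar k)\le\sum_\gamma P_\gamma\big[G(D,\sigma,\omega_\gamma)-G_{\min}\big]\le o(1)(1+\bar k).
$$

Therefore $\bar k=o(1)$.

If the actual signs have a contour surrounding $B_0$, then $X_\gamma=0$ for some nonempty $\gamma$, and $J_\emptyset^2\le1/2$. This event has probability at most $2\bar k$. Hence every block has label $\sigma_\infty$ with probability $1-o(1)$, uniformly in its position. Since the outside labels are deterministic, the boundary condition is a single sign $\sigma=\sigma_\infty$.

### The density jump

Equation (14) and superadditivity imply $\sum_BF_\omega(B)\le o(1)\#D$. By Lemma 1(a), all but a fraction $o(1)$ of the blocks have $F_\omega(B)=o(1)$.

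In those blocks, Lemma 1(b) places $n_B$ and all $\hat n_c$ near the same value, $n_-$ or $n_+$. The label identifies this value as $n_\sigma$ with probability $1-o(1)$. The remaining blocks contribute $o(1)$ to the mean density, because $\langle n_B\rangle\le C[1+|F_\omega(B)|]$. We conclude that

$$
m_D^\sigma=o(1),\qquad \bar n\equiv\frac{\epsilon\langle N_B\rangle}{\xi^3|D|}=n_\sigma+o(1). \tag{19}
$$

Now apply Eq. (12) to the same state at any $\nu'$ with $|\nu'-\nu|\le\epsilon$. By Eq. (19), its boundary term is at most that of Eq. (13). Since $G<0$,

$$
f(\nu')\le f'-(\nu'-\nu)\bar n .
$$

At fixed $\epsilon$, let $f'\downarrow f(\nu)$ along a subsequence on which $\bar n$ converges. The limit is a subgradient of $p$ with respect to $\nu$. Thus, **at every $\nu=\nu_*+o(1)$, the exact pressure has a subgradient within $o(1)$ of $0$ or of $n_*$.**

Let $\nu_c$ be the infimum of those $\nu$ near $\nu_*$ at which the right derivative of $p$ is at least $n_*/2$. Part (i) and convexity give $\nu_c\to\nu_*$. Immediately below $\nu_c$, the subgradient just constructed must be $o(1)$. Immediately above, it must be $n_*+o(1)$. Taking one-sided limits at fixed $\epsilon$, we obtain

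$$
\partial_\nu^-p(\nu_c)=o(1),\qquad \partial_\nu^+p(\nu_c)=n_*+o(1). \tag{20}
$$

These derivatives differ for every sufficiently small $\epsilon>0$.

Finally, choose subgradients in $(\nu,\mu)$ with these first components. By part (i), they can accumulate only in the subdifferential of the limiting pressure. That set is the segment joining $(0,\rho_0(\mu))$ and $(n_*,\rho_0(\mu-n_*))$. Equation (20) selects its endpoints, which proves Eq. (9) and the theorem. ∎

## IV. BOX POTENTIAL

A $(-)$-standard state has no particles near the walls. Lemma 2 produces one from any state at a cost proportional to the surface area. The pressure near the transition is therefore the same for a hard-wall box.

Let $\mathcal A(\rho_B,\rho_F)$ be the Helmholtz free-energy density, the Legendre transform of $p$. The pairs $\boldsymbol\rho^\pm=(\rho_B^\pm,\rho_F^\pm)$ are subgradients at the same chemical potentials. Hence

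$$
\mathcal A\big(v\boldsymbol\rho^++(1-v)\boldsymbol\rho^-\big)=v\mathcal A(\boldsymbol\rho^+)+(1-v)\mathcal A(\boldsymbol\rho^-),\qquad 0\le v\le1. \tag{21}
$$

This is the lever rule, with no error term at nonzero coupling. Along this line, the volume fraction of the boson-rich phase is $v=\lambda_{BF}\rho_B/n_*+o(1)$.

At finite temperature the condition $\rho_0'>g$ reads

$$
-\frac{\lambda_{BF}^2}{T}\Big(\frac{m_FT}{2\pi}\Big)^{3/2}{\rm Li}_{1/2}\big(-e^{\mu_F/T}\big)>\lambda_{BB}. \tag{22}
$$

At $T=0$, let $k_F=\sqrt{2m_F\mu_F}$. Introduce the Born scattering lengths by $\lambda_{BB}=4\pi a_{BB}/m_B$ and $\lambda_{BF}=2\pi a_{BF}(m_B+m_F)/(m_Bm_F)$. The condition becomes

$$
Y\equiv\frac{\rho_0'}{g}=\frac{(m_B+m_F)^2}{2\pi m_Bm_F}\,\frac{k_Fa_{BF}^2}{a_{BB}}>1. \tag{23}
$$

This is the mean-field criterion of Ref. [5], which the theorem turns into a criterion for an actual singularity. For the mass ratios of $^6$Li-$^7$Li and $^6$Li-$^{41}$K, the thresholds of $k_Fa_{BF}^2/a_{BB}$ are approximately $1.56$ and $0.70$.

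At $T=0$ and $n\ge\mu$, Eq. (8) reduces to $w=gn/2+p_F/n$. Its minimum lies in this range when $Y\ge15/8$. Then $n_*=\sqrt{2p_F/g}$, $\nu_*=\sqrt{2gp_F}$, and the fermion density of the boson-rich phase tends to zero. For $1<Y<15/8$, and at every $T>0$ satisfying Eq. (22), that phase retains a nonzero fermion density.

## V. HARMONIC POTENTIAL

In this section we assume the local density approximation (LDA) and use the limiting equation of state from part (i). In concentric isotropic traps, the local chemical potentials $\nu(r)$ and $\mu(r)$ are affine functions of $r^2$.

The minimizer of $W_\nu$ is positive for $\nu>\nu_*(\mu)$ and zero for $\nu<\nu_*(\mu)$. Since $w$ is jointly convex, its minimum $\nu_*(\mu)$ over $n$ is convex. Therefore

$$
\nu(r)-\nu_*\big(\mu(r)\big)
$$

is a concave function of $r^2$ and is positive on at most one interval.

At any temperature and mass ratio, the boson-rich region is consequently empty, a ball, or a single shell. The density jumps at an edge of this region precisely when Eq. (22) holds there. The fermion-boson-fermion sandwich found in Ref. [8] is thus the most complicated radial structure in this regime. Two separate boson-rich regions cannot occur.

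## VI. CONCLUSION

We have proved a first-order phase-separation transition in a continuum Bose-Fermi mixture with short-range repulsion, at fixed weak coupling and at zero or finite temperature. The large-N effective potential gives the correct leading transition point and coexisting densities. The fluctuations it omits can shift the transition but cannot round it.

The proof does not give a numerical value of $\epsilon_0$, and Eq. (2) excludes hard cores and resonant potentials. It does not address the critical region $\rho_0'\approx g$, long-range phase coherence, or the separation between two normal phases found in Ref. [8] outside the present scaling. Extending Lemma 2 to potentials with strong short-distance correlations is a natural next step.

## APPENDIX A: LOCAL STABILITY

We first allow $\nu$ to converge to any real value. Divide $Q$ into small cubes $q$ of side $\ell$ in the original length units, and discard interactions between them. We keep $0<\kappa\le1/4$ and $\ell$ fixed as $\epsilon\to0$, apart from a vanishing adjustment of $\ell$ to fit $Q$.

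Let $q^\circ$ be the part of $q$ farther than $R_0$ from its surface. Take $\ell$ large enough that $q^\circ$ fills a fraction at least $1-\kappa$ of $q$. Fix $n_1$ with $gn_1\ge5(|\nu|+2)$, and put

$$
n_q=\epsilon N_B(q)/\ell^3,\qquad \tilde n_q=\min\{n_1,\lfloor\ell n_q\rfloor/\ell\}.
$$

**Interaction energy.** A potential $V\ge0$ with average $\bar V$ in $q$ satisfies the Neumann form inequality

$$
V+C\kappa^{-1}\|V\|_{3/2}(-\nabla^2)\ge(1-\kappa)\bar V. \tag{A1}
$$

Indeed, split a wave function into its mean $u_0$ and the remainder $u_1$, and use $|u|^2\ge(1-\kappa)|u_0|^2-\kappa^{-1}|u_1|^2$. By the Hölder and Sobolev-Poincaré inequalities, both $\int V|u_1|^2$ and $\bar V\|u_1\|^2$ are at most $C\|V\|_{3/2}\|\nabla u\|^2$.

Apply Eq. (A1) to $U_{BB}(x_1-x_2)$ as a function of $x_1$. Its average is at least $g\epsilon^2\ell^{-3}1_{q^\circ}(x_2)$. A second application in $x_2$ gives

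$$
U_{BB}(x_1-x_2)+o(\epsilon)(-\nabla_1^2-\nabla_2^2)\ge(1-\kappa)^3g\epsilon^2/\ell^3 .
$$

In each number sector, sum over pairs with the weight $\min(1,n_1/n_q)$. This uses only $o(1)H_B$.

Let $N_F^\circ$ count the fermions in $q^\circ$. The Pauli principle gives $\kappa H_F\ge n_1N_F$ when $N_F$ exceeds a constant depending on $\kappa$, $\ell$, and $n_1$. Below that constant, apply Eq. (A1) to $\sum_jU_{BF}(x-y_j)$ for each boson. In both cases, within $q$,

$$
U+\kappa(H_B+H_F)\ge\ell^3(1-\kappa)^3\frac g2\,n_q\min(n_q,n_1)+(1-\kappa)\tilde n_qN_F^\circ-o(1). \tag{A2}
$$

For $\kappa=1/4$, the right side is at least $(|\nu|+1)\epsilon N_B-C\ell^3$. The ideal-gas variational principle also gives

$$
\Big\langle\tfrac12(H_B+H_F+\epsilon N_B)-(\mu+\tfrac14)N_F\Big\rangle_Q-TS(\omega_Q)\ge-C\xi^3|Q|.
$$

Adding these estimates yields $F_\omega(Q)\ge E_\omega(Q)/4-C|Q|$, the second assertion of Lemma 1(a).

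**Entropy.** By subadditivity, $S(\omega_Q)$ is at most the entropy of all bosons in $Q$ plus the entropies of the fermions in the individual cubes $q$.

Conditioning the fermions in $q$ on $\tilde n_q$ lowers their mean entropy by at most $\ln(n_1\ell+2)$. Given $\tilde n_q$, their remaining Hamiltonian is the ideal-gas operator $(1-\kappa)(H_F+\tilde n_qN_F^\circ)$. Its grand potential is at least $-\ell^3p_F(\mu-\tilde n_q)$, up to an error per volume that vanishes as $\kappa\to0$ and $\ell\to\infty$. This follows from Neumann bracketing between $q^\circ$ and the surface shell, uniformly for $\tilde n_q\le n_1$.

For the bosons, let $k_1$ be the smallest nonzero Neumann momentum in $Q$, so that $k_1^2\propto\epsilon$. In terms of the mode occupations $N_k$,

$$
(1-\kappa)H_B+\kappa\epsilon N_B=\tfrac12k_1^2N_{\rm ex}+\sum_ke_kN_k .
$$

Here $e_k=(1-\kappa)k^2+O(\epsilon)$ and $e_k\ge k^2/4+\kappa\epsilon$. The ideal gas with energies $e_k$ has limiting pressure $(1-\kappa)^{-3/2}p_B$. Its zero mode contributes only $O(|\ln\epsilon|)$ to the grand potential.

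The remaining terms per unit volume of $q$ are

$$
(1-\kappa)^3\frac g2n_q\min(n_q,n_1)-(\nu+\kappa)n_q+p_F(\mu)-p_F(\mu-\tilde n_q).
$$

This is at least $W_\nu(n_q)-C(\kappa+1/\ell)$ for $n_q\le n_1$, and at least $n_q$ otherwise. Let $\kappa\to0$ and $\ell\to\infty$ sufficiently slowly with $\epsilon$. We obtain

$$
F_\omega(Q)\ge c_Q\,\epsilon\xi^{-3}\langle N_{\rm ex}\rangle+|Q|\,\Big\langle{\rm Av}_q\min\{W_\nu(n_q),n_q\}\Big\rangle-o(1). \tag{A3}
$$

Here $c_Q>0$, ${\rm Av}_q$ is the average over small cubes, and $W_\nu$ may be evaluated at the limiting parameters. At $\nu_*$ this proves the first assertion of Lemma 1(a).

**Trial states and part (i).** Take a cell and remove a surface layer of thickness $R_0$. In the remaining cube, put the ideal Dirichlet Gibbs states of bosons at chemical potential $0$ and of fermions at $\mu-n$. Then displace the boson field by $\sqrt{n/\epsilon}$ in the whole cell.

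The constant displacement changes neither the entropy nor the kinetic energy. The thermal boson density is bounded by the ideal critical density. By Wick's theorem, the two interaction energies are at most $(n+C\epsilon)\langle N_F\rangle$ and $\frac g2(n+C\epsilon)^2\xi^3$. Hence

$$
F_\omega(c)\le W_\nu(n)+o(1). \tag{A4}
$$

Products of these states give $f\le\min W_\nu+o(1)$. Equation (A3) and superadditivity give the reverse bound. Since the convergent parameter sequence was arbitrary, part (i) follows. For $\nu\to\nu_*$ and $n=n_\sigma$, Eq. (A4) also supplies $\sigma$-standard cell states with $F=o(1)$.

**Proof of Lemma 1(b).** If $F_\omega(Q)\to0$, Eq. (A3) gives the claim on $N_{\rm ex}$ and

$$
\Big\langle{\rm Av}_q\min_\pm|n_q-n_\pm|\Big\rangle\to0. \tag{A5}
$$

It remains to exclude a fine mixture of the two densities.

Let $\Phi$ be a bounded function of the boson positions, and let $\bar\Phi$ be its average over $x_1\in Q$. They have the same expectation when particle 1 is in the constant mode. In the $N$-boson sector, their expectations therefore differ by at most $4\|\Phi\|_\infty(\langle N_{\rm ex}\rangle/N)^{1/2}$. Summing over sectors with the Cauchy-Schwarz inequality gives

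$$
\big|\langle n_Q(\Phi-\bar\Phi)\rangle\big|\le4\|\Phi\|_\infty\Big(\langle n_Q\rangle\frac{\epsilon\langle N_{\rm ex}\rangle}{\xi^3|Q|}\Big)^{1/2}\to0. \tag{A6}
$$

Put $\varphi(n)=\max(0,1-n/n_*)$ and $y={\rm Av}_q\,\varphi(n_q)$. Choose $\Phi=\varphi(n_q)$ for the cube $q$ containing $x_1$. Bose symmetry and Eq. (A5) give

$$
\langle n_Q\Phi\rangle=\langle{\rm Av}_q\,n_q\varphi(n_q)\rangle\to0 .
$$

Since $\bar\Phi=y+O(\epsilon)$, Eq. (A6) gives $\langle n_Qy\rangle\to0$. Equation (A5) also gives $\langle|n_Q-n_*(1-y)|\rangle\to0$. Thus $\langle y(1-y)\rangle\to0$, and the second claim follows.

For the third claim, put $Z=n[\zeta]-n_Q$ and choose

$$
\Phi=\big(|Q|\zeta(x_1/\xi)-1\big)\frac{Z}{1+|Z|}.
$$

Then $\bar\Phi=O(\epsilon)$ and $\langle n_Q\Phi\rangle=\langle Z^2/(1+|Z|)\rangle$. Equation (A6) implies $\langle|Z|\rangle\to0$. ∎

## APPENDIX B: STANDARD BOUNDARY LAYERS

To prove Lemma 2, we discard a thin surface layer, measure the local phase from the discarded bosons, and rotate the remaining bosons to match the standard amplitude. Distances are in units of $\xi$ and are measured in the maximum norm.

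**Geometry.** Let $1/t$ and $r\ge3$ be integers, and put $L=r^3$. Lattice cubes of side $L$ are called *tiles*. Let $A$ be a finite union of tiles with surface $\Sigma$, and put $e_b=\max\{F_\omega(b),0\}$ for each tile $b$. Lemma 1(a) for cubes of side $t$, together with superadditivity, gives

$$
E_\omega(X)\le C\big[|X|+e_b+o(1)\big] \tag{B1}
$$

for every union $X$ of such cubes in $b$.

A tile touching $\Sigma$ is *good* if $e_b\le\delta$ and $\langle d_c^\sigma\rangle\le\delta$ for at least one of its cells. Otherwise it is *bad*, and then $m_b^\sigma+e_b/\delta\ge1$. Put $t_b=t$ for good tiles and $t_b=1$ for bad tiles.

Let $\chi_b$ vanish within distance $t_b$ of the part of $\Sigma$ touching $b$, equal one beyond distance $2t_b$, and be linear in the distance between. Put $\chi=\min_b\chi_b$. Let $\mathcal L\subset A$ be the union of the corresponding neighborhoods of width $3t_b$.

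The *frame* of a tile consists of its points within distance $r$ of at least two faces. Its volume is at most $12L^{5/3}$. Outside the frame only the tile's own cutoff acts, so

$$
|\mathcal L\cap b|\le C(t_bL^2+L^{5/3}).
$$

Finally, define $h_b$ in $b$ as the distance to the faces shared with other tiles of $A$, divided by $r$ and truncated at one. If there is no such face, put $h_b=1$. Extend $h_b$ by zero to the rest of $A$. On $\mathcal L\cap b$ outside the frame, $h_b=1$.

**The new state.** Mix the boson field $\phi$ with an auxiliary vacuum field $\phi_{\rm v}$. Keep $\chi\phi+\sqrt{1-\chi^2}\,\phi_{\rm v}$ and discard the orthogonal combination. Do the same for the fermion field $\psi$.

If $\sigma=+$, choose in each good tile a cube $O_b$ of side $t$ touching $\Sigma$. There $\chi=0$, so its constant boson mode $z_b$ is discarded. Embed the occupation space $\ell^2(\mathbb N)$ of this mode in $\ell^2(\mathbb Z)$, and let $e^{i\theta_b}$ be the lowering shift. On the embedded space,

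$$
z_b=e^{i\theta_b}(z_b^\dagger z_b)^{1/2}. \tag{B2}
$$

Measure this canonical phase $\theta_b\in[0,2\pi)$, with finitely many outcomes and precision $\epsilon$. Given the outcome, choose $\vartheta_b=-\theta_b$ with probability $1-\theta_b/2\pi$, and $\vartheta_b=2\pi-\theta_b$ otherwise. Both choices undo the phase, and their conditional mean is zero. In bad tiles, or if $\sigma=-$, put $\theta_b=\vartheta_b=0$.

Multiply the retained boson field by $e^{i\vartheta}$, where $\vartheta=\sum_b\vartheta_bh_b$. Then displace it by $(1-\chi)\sqrt{n_\sigma/\epsilon}$. The average over all outcomes is a $\sigma$-standard state $\omega'$.

**Its cost.** Let $\Psi$ be a purification of $\omega$ tensored with the auxiliary vacua, and let $u(x)=\sqrt\epsilon\,\phi(\xi x)\Psi$. Then

$$
\xi^{-3}\langle H_B\rangle=\int\|\nabla u\|^2,\qquad \epsilon\xi^{-3}\langle N_B\rangle=\int\|u\|^2 .
$$

The measured phases commute with the retained fields, so the new state is described by

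$$
u'=\chi e^{i\vartheta}u+(1-\chi)\sqrt{n_\sigma}\,\Psi . \tag{B3}
$$

Squared norms below include the average over the random choices. The zero mean of $\vartheta_b$ removes the cross term in the phase rotation:

$$
\|\nabla(e^{i\vartheta}u)\|^2\le\|\nabla u\|^2+4\pi^2\sum_b|\nabla h_b|^2\|u\|^2 .
$$

The interactions are integrals of squared norms of the pair amplitudes $\phi(x)\phi(y)\Psi$ and $\phi(x)\psi(y)\Psi$. Up to unitary factors, and a factor $\chi\le1$ for the fermion, each new amplitude is a convex combination of the old one and amplitudes with boson fields replaced by $\sqrt{n_\sigma/\epsilon}$. Replacements occur only where $\chi<1$. Convexity of the squared norm and Eq. (2) bound the resulting increase of $F$ by $C[E_\omega(\mathcal L)+|\mathcal L|]$. The chemical-potential terms obey the same bound. So does the fermion kinetic energy, since the gradient of $\chi$ in the original units is at most $1/(t\xi)$.

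Concavity of the entropy, and monotonicity of the conditional entropy under measurement of the discarded system, give

$$
S(\omega')\ge S(\omega)-S(\text{discarded}).
$$

We bound the last term by subadditivity over species and over cubes of side $t$ in $\mathcal L$. For either species, a state with one-body density matrix $\varrho$ has entropy at most ${\rm tr}\,\varsigma(\varrho)$, where $\varsigma(x)=(1+x)\ln(1+x)-x\ln x$ is increasing. In each cube the discarded matrix is $\sqrt{1-\chi^2}\,\varrho\sqrt{1-\chi^2}$, whose eigenvalues do not exceed those of the original $\varrho$. The ideal Bose gas variational principle gives

$$
T\,{\rm tr}\,\varsigma(\varrho)\le{\rm tr}[(-\nabla^2+\epsilon)\varrho]+C(t\xi)^3
$$

in the original units. The entropy therefore also costs at most $C[E_\omega(\mathcal L)+|\mathcal L|]$.

Differentiating Eq. (B3) and collecting these bounds, we find

$$
F_{\omega'}(A)-F_\omega(A)\le C\big[E_\omega(\mathcal L)+|\mathcal L|\big]+C\sum_b\int|\nabla h_b|^2\|u\|^2+2\int|\nabla\chi|^2\big\|e^{i\vartheta}u-\sqrt{n_\sigma}\Psi\big\|^2 . \tag{B4}
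$$

By Eq. (B1), the first two terms contribute at most $C(t_bL^2+L^{5/3}+e_b)$ per tile touching $\Sigma$. The last term contributes at most $Ct^{-2}(L^{5/3}+e_b)$ in a frame, and $C(L^2+e_b)$ in the rest of a bad tile. In the rest of a good tile it contributes at most

$$
2t^{-2}\int_b\big\|e^{-i\theta_b}u-\sqrt{n_\sigma}\Psi\big\|^2 . \tag{B5}
$$

At fixed $t$ and $L$, expression (B5) tends to zero as $\delta,\epsilon\to0$. Indeed, Lemma 1(b) and the definition of a good tile give $\langle|n_b-n_\sigma|\rangle\to0$, which settles the case $\sigma=-$.

For $\sigma=+$, the integral over $b$ of the squared deviation of $u$ from its average equals $\epsilon\xi^{-3}\langle N_{\rm ex}\rangle\to0$. We may thus replace $u$ by its average $\bar u$ over $O_b$. By Eq. (B2), up to the vanishing rounding error,

$$
e^{-i\theta_b}\bar u=\big[\epsilon z_b^\dagger z_b/(t\xi)^3\big]^{1/2}\Psi .
$$

The operator $N_B(O_b)-z_b^\dagger z_b$ is nonnegative, commutes with $N_B(O_b)$, and has expectation at most $\langle N_{\rm ex}\rangle$. Lemma 1(b) also gives $\langle|n_{O_b}-n_*|\rangle\to0$. Since $(\sqrt x-\sqrt y)^2\le|x-y|$, the last vector approaches $\sqrt{n_*}\Psi$, as required.

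Choose $t$ small, then $L$ large, and then $\delta$ small. Equation (B4) becomes

$$
F_{\omega'}(A)\le F_\omega(A)+\sum_{b\ \text{touching}\ \Sigma}\Big(\frac\eta3L^2+C_0L^2m_b^\sigma+C_\eta e_b\Big). \tag{B6}
$$

The constant $C_0$ comes from the layers of unit thickness in bad tiles. It does not depend on $\eta$, and we may enlarge it so that $C_0\ge2\tau$.

**From tiles to blocks.** It remains to remove the term $C_\eta e_b$. Put $e_*=27(1+C_0)$, choose an integer $M\ge3C_\eta e_*/\eta$, and set $K=ML$.

Remove from $D$ all blocks with $F_\omega(B)>e_*K^2$. If there are $k$ of them, the remainder $D'$ satisfies

$$
F_\omega(D')\le F_\omega(D)-e_*K^2k .
$$

For $j=0,\dots,M-1$, let $A_j$ be $D'$ with its outer $j$ layers of tiles removed. Lemma 1(a) gives $F_\omega(A_j)\le F_\omega(D')+o(1)\#\partial D'$. The surface tiles of different $A_j$ are distinct and lie in blocks of $\partial D'$. In each such block, $\sum_be_b\le e_*K^2+o(1)$.

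Averaging over $j$, we find a value for which the sum in Eq. (B6) is at most

$$
K^2\sum_{B\in\partial D'}\Big(\frac{2\eta}3+C_0m_B^\sigma+o(1)\Big).
$$

Make the state in this $A_j$ standard, and fill $D\setminus A_j$ with the standard cell states of Eq. (A4). The filling costs $o(1)(\#\partial D'+k)$.

At most $26k$ blocks of $\partial D'$ are not in $\partial D$, and each costs at most $(1+C_0)K^2$. The gain $e_*K^2k$ pays for these blocks and for the term $o(1)k$. This proves Eq. (11). ∎
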